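\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Sth}{S^3}
\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tO}{\widetilde{\Omega}}
\def\co{\colon\thinspace}

\begin{document}

\title{Band sums, concordance, and hidden symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every knot in $\Sth$ is concordant to a hyperbolic knot whose complement admits hidden symmetries. Moreover, any finitely many concordance classes can be represented by such knots with commensurable complements. Both statements follow from a result on band sums: the components of any null-homologous two-component link in any closed oriented 3-manifold can be joined by a single band to give a hyperbolic knot whose complement covers an orbifold with a rigid cusp, and one orbifold serves for any finite list of links.
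\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Hyperbolic 3-orbifolds of finite volume that have a finite cover in common are called \emph{commensurable}. A \emph{hidden symmetry} of such an orbifold $M$ is an isometry between two of its finite covers that is not the lift of an isometry of $M$. Neumann and Reid showed that a hyperbolic knot complement in $\Sth$ admits hidden symmetries exactly when it covers an orbifold with a rigid cusp (see \cite[Prop 9.1]{NR}). They conjectured that this happens only for the figure 8 knot and the two dodecahedral knots of \cite{AR} (see \cite[Problem 3.64]{Kirby}).

Much of the later work looks for topological properties of a knot that exclude hidden symmetries. Apart from the figure 8 knot, they are excluded for two-bridge knots \cite{RW} and for certain highly twisted knots \cite{HMW}. Hoffman excluded them for small knots that have a non-trivial exceptional surgery or are cyclically commensurable with another knot \cite{Hof1,Hof2}. One reason to want such results is that, in the absence of hidden symmetries, commensurability places strong conditions on the knots themselves. Boileau, Boyer, Cebanu, and Walsh proved that distinct knots with commensurable complements must then be fibered and of the same genus \cite{BBCW}.

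DeBlois, Gharagozlou, and Hoffman disproved the conjecture of Neumann and Reid with four further knots, found by a computer search \cite{DGH}. Their examples leave open how special a knot with hidden symmetries has to be, and how much two such knots must have in common if their complements are commensurable. Our first theorem says that, up to smooth concordance, there is no restriction of either kind.

\begin{thm}\label{mainthm1}
Let $J_1,\dots,J_k$ be knots in $\Sth$. There are hyperbolic knots $K_1,\dots,K_k$, with $K_i$ concordant to $J_i$, whose complements admit hidden symmetries, are commensurable, and have the same volume. The commensurability class can be chosen in infinitely many ways.
\end{thm}

In particular, every concordance invariant takes all of its values on knots with hidden symmetries. That every knot is concordant to a hyperbolic knot is a theorem of Myers \cite{Myers83}.

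Each concordance in Theorem \ref{mainthm1} has a single saddle. A \emph{fusion} of an oriented two-component link is a knot obtained by joining the components with one band, compatibly with their orientations. Our second theorem produces hidden symmetries by a fusion of an arbitrary link.

\begin{thm}\label{mainthm2}
For $i=1,\dots,k$, let $L_i$ be an oriented two-component link in a closed, connected, oriented 3-manifold $Y_i$, with $[L_i]=0$ in $H_1(Y_i;\Z)$. There are fusions $K_i$ of $L_i$ and a hyperbolic orbifold $Q$ with a single cusp, of type $S^2(3,3,3)$, such that each $Y_i-K_i$ is a 12-fold cover of $Q$ and admits hidden symmetries. Infinitely many pairwise incommensurable orbifolds $Q$ arise in this way.
\end{thm}

For links in $\Sth$ the homological condition is vacuous. Thus any two knots have a band sum with hidden symmetries, and the unlink gives ribbon knots with hidden symmetries. Taking $k=2$ and $Y_1=\Sth$, we see that every closed orientable 3-manifold contains a hyperbolic knot whose complement is commensurable with a knot complement in $\Sth$.

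The proof starts from the figure 8 knot complement, which is a 12-fold cover of a Bianchi orbifold. Surgery in the orbifold preserves the rigid cusp, but it acts on all twelve sheets at once, and the difficulty is to control its effect on the cover. We find a curve in the orbifold with one lift that bounds a disk after a single band move on the knot. Iterated commutators then give a curve whose monodromy is a 3-cycle and all of whose lifts bound disks. This curve behaves like the meridian of a branch locus that involves only three sheets, although a manifold cover of an orbifold cannot have such a branch locus. We use it to perform essentially arbitrary surgeries on the cover.

Several ingredients are adapted from familiar ones. The commutators work as they do for Brunnian links and claspers \cite{Habiro}, and the surgery step is a variant of the Montesinos trick \cite{Mont}. Dehn fillings of orbifolds that leave a rigid cusp in place were studied in \cite{CDHMMW}.

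We collect background in $\S$\ref{sect:background} and describe the curve in the Bianchi orbifold in $\S$\ref{sect:fig8}. The commutators are constructed in $\S$\ref{sect:capped} and the surgeries in $\S$\ref{sect:surgery}. Both theorems are proved in $\S$\ref{sect:proofs}, and $\S$\ref{sect:remarks} discusses what the method leaves open.

\section{Background}\label{sect:background}

All manifolds and orbifolds are oriented, and $\pi_1$ denotes the orbifold fundamental group. We do not distinguish between a cusped orbifold and its compact core. We write $[y,y']=yy'y^{-1}y'^{-1}$, and monodromy acts on the right.

We use two standard facts about compression bodies. Cutting a compression body along disjoint disks gives a union of compression bodies. If a compression body is attached to another manifold along its positive boundary, then any arc in the union can be isotoped off the compression body, by general position with respect to a spine.

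\subsection{Rigid cusps}

A cusp is \emph{rigid} if its cross section is $S^2(3,3,3)$, $S^2(2,3,6)$, or $S^2(2,4,4)$. The next lemma allows us to build our covers topologically.

\begin{lem}\label{lem:rigid}
Let $Q$ be a compact 3-orbifold with boundary $S^2(3,3,3)$. Let $M\to Q$ be a 12-fold cover by a one-cusped hyperbolic manifold. Then $\pi_1(Q)$ is isomorphic to a lattice $\Gamma_Q\subset PSL(2,\mathbb{C})$ that contains $\pi_1(M)$ with index 12, and $\Hth/\Gamma_Q$ has a single cusp, of type $S^2(3,3,3)$. Furthermore, $M$ admits hidden symmetries.
\end{lem}

\begin{proof}
The group $\pi_1(Q)$ acts by conjugation on the normal core of $\pi_1(M)$. By Mostow--Prasad rigidity, the holonomy of $M$ therefore extends to a homomorphism from $\pi_1(Q)$ onto a group $\Gamma_Q$ of isometries of $\Hth$.

The group $P_Q=\pi_1(\partial Q)$ has no non-trivial finite normal subgroup, and its index 12 subgroup $\pi_1(\partial M)$ embeds in $\Gamma_Q$. Hence $P_Q$ embeds in $\Gamma_Q$. It fixes the fixed point of $\pi_1(\partial M)$, so it meets $\pi_1(M)$ exactly in $\pi_1(\partial M)$. It follows that $[\Gamma_Q:\pi_1(M)]=12$, that $\pi_1(Q)\to\Gamma_Q$ is injective, and that $\Gamma_Q=P_Q\cdot\pi_1(M)$. Thus $P_Q$ is the full cusp group. Since $P_Q$ is generated by elements of order 3, the group $\Gamma_Q$ preserves orientation.

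A symmetry of $M$ preserves the kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$, which is a line. A rotation of order 3 in $P_Q$ preserves no line. So it commensurates $\pi_1(M)$ without normalizing it.
\end{proof}

\subsection{Two existence theorems}

The first theorem is due to Gonz\'alez-Acu\~na \cite{GA} and Johnson \cite{Johnson}. See \cite{JL} for the form with specified peripheral elements.

\begin{thm}\label{thm:johnson}
Let $\A$ be a finite group which is the normal closure of an element $g$. There is a knot $J\subset\Sth$ and a surjection $\pi_1(\Sth-J)\to\A$ that sends the meridian to $g$ and the longitude to $1$.
\end{thm}

The condition on the longitude is easy to arrange. Replace $J$ by its connected sum with its reversed mirror image, and fold one summand onto the other.

Call a compact 3-manifold \emph{excellent} if it is Haken, boundary irreducible, atoroidal, and anannular. If its boundary is connected and has genus at least 2, then it is hyperbolic with geodesic boundary \cite{ThurstonBAMS}, so its finite covers are also excellent.

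\begin{thm}[{Myers \cite[Thm 1.1]{Myers93}}]\label{thm:myers}
Let $X$ be a compact connected 3-manifold with no sphere in its boundary. Every properly embedded arc in $X$ is homotopic, relative to its endpoints, to an embedded arc with excellent exterior.
\end{thm}

\subsection{Frames}\label{sect:frames}

Let $\Fr X$ denote the bundle of oriented frames of a 3-manifold or 3-orbifold $X$. It is a manifold, and orbifold covers induce ordinary covers of frame bundles. The kernel of the surjection $\pi_1(\Fr X)\to\pi_1(X)$ is generated by the class $\kappa$ of a full turn. This class is central and $\kappa^2=1$.

Let $P$ be an oriented surface made of disks and bands, with a fixed trivialization of its tangent bundle. An embedding of $P$ in a connected 3-manifold $N$ lifts to $\Fr N$. So it gives a homomorphism, up to conjugacy, from the fundamental group of each component of $P$ to $\pi_1(\Fr N)$. A \emph{crossing change} pushes a finger of one band along a guiding arc and through the band at the far end of the arc.

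\begin{lem}\label{lem:ribbons}
Two embeddings of $P$ in $N$ that give the same homomorphisms to $\pi_1(\Fr N)$ are related by isotopies and crossing changes.
\end{lem}

\begin{proof}
The two lifts of the spine of $P$ to $\Fr N$ are homotopic. A generic homotopy of a graph in $N$ is an isotopy except at finitely many crossings of edges. So after isotopies and crossing changes, the embeddings agree except for an even number of full twists in each band. Two full twists can be removed by one crossing change of a band with itself.
\end{proof}

\section{A crossing circle for the figure 8 knot}\label{sect:fig8}

Let $\omega=e^{2\pi i/3}$, let $\Gamma=PSL(2,\Z[\omega])$, and put
$$\mu=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
\nu=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix},\quad
r=\begin{pmatrix}\omega&0\\0&\omega^{2}\end{pmatrix},\quad
s=\begin{pmatrix}0&\omega\\-\omega^2&0\end{pmatrix}.$$
In $\Gamma$ we have $r^3=s^2=1$, $srs=r^{-1}$, and $s\mu s=\nu$. The subgroup $\langle\mu,\nu\rangle$ has index 12. It is the group of the figure 8 knot $K$, and $\mu$ and $\nu$ are conjugate meridians (see \cite{Riley} and \cite[$\S$1.4]{MR}). Write $M_0\to Q_0=\Hth/\Gamma$ for the corresponding cover.

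The orbifold $Q_0$ is the double of the tetrahedron that lies above the unit hemisphere and over the triangle with vertices $0$ and $e^{\pm\pi i/6}/\sqrt3$. Its cusp has type $S^2(3,3,3)$. Its singular set has a vertex $v_0$ with isotropy group $\langle r,s\rangle\cong D_3$, and two vertices $v_1,v_2$ with isotropy group $A_4$. There are six edges:
\begin{itemize}
\item edges $e,b_1,b_2$ of order 3, from the cusp to $v_0,v_1,v_2$ respectively;
\item edges $a_1,a_2$ of order 2, from $v_0$ to $v_1,v_2$;
\item an edge $f$ of order 3, from $v_1$ to $v_2$.
\end{itemize}
The edge $e$ is the image of the geodesic from $0$ to $\infty$, folded in half by $s$. Its preimage in $M_0$ consists of two arcs from the cusp to itself.

Let $W$ be a regular neighborhood of $\partial Q_0\cup e$. Its frontier $\Sigma$ is a sphere with cone points of orders $2,2,3,3$. The preimage of $W$ in $\Hth$ may be pictured as the $\Gamma$-orbit of a horoball about $\infty$ and of a thin tube about the geodesic from $0$ to $\infty$.

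On the horosphere, draw the edges of the triangular lattice $\Z[\omega]$, outside the tubes. Six of them reach the tube over $0$, at the arguments $j\pi/3$. Continue each one down the tube, turning through the angle $\pi/6$, until it reaches the unit hemisphere. Since $s$ fixes $\pm e^{\pi i/6}$, the six endpoints are exactly the points at which the axes of the three involutions in $\langle r,s\rangle$ leave the tube. The $\Gamma$-orbit of these arcs is a family of disjoint lines. It projects to an embedded arc $\alpha\subset\Sigma$ joining the two cone points of order 2. Let $\ell\subset\Sigma$ be the boundary of a regular neighborhood of $\alpha$.

Let $W_0\subset\Sth$ be the union of the preimage of $W$ and the solid torus neighborhood of $K$. It is a handlebody of genus 3.

\begin{lem}\label{lem:circle}
The curve $\ell$ represents $[\mu,s]=\mu\nu^{-1}$. There is an oriented two-component link $K'\subset W_0$ such that:
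\begin{enumerate}
\item $K$ is a fusion of $K'$ along a band in $W_0$;
\item $W_0$ is a regular neighborhood of a graph containing $K'$;
\item $K'$ misses one of the lifts of a meridian disk of $e$;
\item some component of the preimage of $\ell$ maps homeomorphically to $\ell$ and bounds a disk in $W_0-K'$.
\end{enumerate}
\end{lem}

\begin{proof}
The stabilizer of the line through the lattice edge $[0,1]$ is generated by the involutions $s$ and $\mu s\mu^{-1}$. Their product is $\mu\nu^{-1}$, which proves the first statement.

This element lies in the knot group, so the line projects to a simple closed curve $\tilde\alpha\subset M_0$ that runs twice over $\alpha$. It consists of the edge $[0,1]$, the image of this edge under $s$, and two strands on a single tube. The two edges are meridians of $K$ at the two ends of the tube, because they follow the translations $\mu$ and $\nu$. The two strands are diametrically opposite, so they cobound a twisted strip containing the core of the tube.

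This strip joins two meridian disks of $K$ to form a disk $\Delta\subset W_0$ with boundary $\tilde\alpha$. The knot meets $\Delta$ in two points. They have opposite signs, since $\mu\nu^{-1}$ is null-homologous in $M_0$. The core of the tube extends to an arc $\delta\subset\Delta$ joining them.

In a product neighborhood $\Delta\times[-1,1]$, replace the two strands $\partial\delta\times[-1,1]$ of $K$ by $\delta\times\{\pm1\}$. The result is an oriented two-component link $K'$ that satisfies (1) and misses $\Delta$. Now $W_0$ is a regular neighborhood of the union of $K$, the band $\delta\times[-1,1]$, and the core of the second tube. This gives (2), and the second tube gives (3). The two curves parallel to $\tilde\alpha$ cover $\ell$ with degree one, which gives (4).
\end{proof}

\begin{lem}\label{lem:killell}
The group $\Gamma/\ncl{\ell}$ is generated by $\mu$ and has order dividing 3. The monodromy of $M_0\to Q_0$ takes values in $A_{12}$ and is non-trivial on $\ell$.
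\end{lem}

\begin{proof}
Let $\Lambda\subset\Gamma$ be the group of translations. It is generated by the three conjugates $r^j\mu r^{-j}$, whose product is trivial. Since $\Z[\omega]$ is Euclidean, $\Gamma$ is generated by $\Lambda$ and $s\Lambda s$. In the quotient, $s$ commutes with $\mu$ and inverts $r$, so it normalizes the image of $\Lambda$. Hence the quotient is the image of $\Lambda$ and is abelian. The three conjugates of $\mu$ then coincide, which proves the first statement.

Since $\ell$ is a commutator, $\Gamma$ has no quotient of order 2, so the monodromy is even. If it were trivial on $\ell$, a group of order at most 3 would act transitively on twelve sheets.
\end{proof}

\section{Curves whose lifts bound disks}\label{sect:capped}

\subsection{Enlarging the monodromy}

Extend $W$ to a regular neighborhood $B$ of the union of $\partial Q_0$ and the singular set, keeping $\ell$ on its boundary. Let $V$ be a solid torus neighborhood of a copy of $\ell$ pushed slightly out of $B$. Let $g\in A_{12}$ be the monodromy of $\ell$. By Lemma \ref{lem:killell}, the group
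$$\A=(A_{12})^k$$
is the normal closure of $(g,\dots,g)$. Take a knot $J$ as in Theorem \ref{thm:johnson}. Replace $V$ by the exterior of $J$, gluing the meridian of $J$ to a longitude of $V$ and the longitude of $J$ to the meridian of $V$.

Call the resulting orbifold $Q=B\cup E$, where $E$ is a manifold that meets $B$ in the connected surface $\partial E$. The surjection of Theorem \ref{thm:johnson} agrees on $\partial V$ with $k$ copies of the old monodromy. We obtain 12-fold manifold covers $p_i\co M_i\to Q$, for $i=1,\dots,k$. They agree with $M_0\to Q_0$ over $B$, and their joint monodromy $\pi_1(E)\to\A$ is onto. Killing $\ell$ kills the group of $J$, so
\begin{equation}\label{eq:kill}
\pi_1(Q)/\ncl{\ell}\cong\Gamma/\ncl{\ell}.
\end{equation}

Write $M_i=B_i\cup E_i$ for the preimages of $B$ and $E$. Filling $\partial M_i$ along the meridian of the figure 8 knot turns $B_i$ into a handlebody $H_i\supset W_0$. Let $K_i$ and $K_i'$ be the copies of $K$ and $K'$ in $H_i$. Let $C_i$ be the exterior of $K_i'$ in $H_i$, and put $N_i=C_i\cup E_i$. Thus $M_i$ and $N_i$ are the exteriors of $K_i$ and $K_i'$ in the closed manifold $H_i\cup E_i$. Both $B_i$ and $C_i$ are compression bodies, the latter by Lemma \ref{lem:circle}(2).

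We will modify this picture in two ways, keeping the same notation. In this section we \emph{drill tunnels}, that is, we move neighborhoods of properly embedded arcs from $E$ to $B$. This does not change $Q$, $M_i$, or $N_i$. It adds 1-handles to $B_i$ and $C_i$, and $\pi_1(E)\to\A$ remains onto. Later we change $E$ away from its boundary.

\subsection{Taut multicurves}

The following condition will be needed to prove hyperbolicity. It is a form of Whitehead's cut vertex criterion \cite{Whitehead}.

Choose a meridian disk in $B$ for each singular edge and each tunnel. The lifts of these disks cut the universal cover $\widehat B$ of $B$ into balls and copies of $\mathbb{R}^2\times I$, arranged as a tree. Let $\lambda\subset\partial E$ be a multicurve, each component of which meets the disks. On the sphere or plane by which a piece faces $E$, we obtain a graph. Its vertices are the lifted disks, and its edges are the arcs of the preimage of $\lambda$. We call $\lambda$ \emph{taut} if each of these graphs is connected and has no loops and no cut vertices. Adding a parallel copy of a component preserves tautness.

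\begin{lem}\label{lem:taut}
If $\lambda$ is taut, then its components have infinite order in $\pi_1(B)$, and $\partial E_i-p_i^{-1}(\lambda)$ is incompressible in $B_i$.
\end{lem}

\begin{proof}
As there are no loops, a lifted component never backtracks in the tree of pieces. This gives the first statement.

For the second, lift a compressing disk to $\widehat B$. Isotope it, keeping its boundary off the preimage of $\lambda$, so that its boundary meets the lifted meridian disks minimally. Remove closed curves of intersection. If an intersection remains, then an outermost arc gives an arc of the boundary that runs from a vertex of one of the graphs to the same vertex and misses all edges. This is not a cut vertex, so one side of the arc is a disk containing no other vertex. As there are no loops, that side contains no edge, and we can reduce the intersection.

So the boundary lies in one piece and misses a connected graph. It therefore bounds a disk disjoint from the graph, a contradiction.
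\end{proof}

\begin{lem}\label{lem:start}
Before any tunnel is drilled, $\ell$ is a component of a taut multicurve.
\end{lem}

\begin{proof}
The six disks cut $\partial E$ into four pairs of pants. Let $y_1$ follow $\alpha$ from $a_1$ to $a_2$ and return along $f$. Let $y_2$ follow the arc of $\Sigma$ from $b_1$ to $b_2$ that misses $\alpha$, and return along $f$. These curves cross the disks in the cyclic orders $(a_1,e,e,a_2,f)$ and $(b_1,e,e,b_2,f)$. They can be drawn disjoint from each other and from $\ell$.

In each pair of pants, $y_1\cup y_2$ joins one boundary component, $e$ or $f$, to each of the other two. Two such arcs lift to two of the three families of edges in the triangular tiling of the sphere or plane. These lifts form a graph that contains every vertex and whose faces are embedded quadrilaterals. This graph is connected and has no cut vertex. All remaining arcs of $\ell\cup y_1\cup y_2$ are essential arcs from $e$ to $e$. They lift to diagonals of the quadrilaterals, so they do not give loops.
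\end{proof}

\begin{lem}\label{lem:tunnel}
Let $y$ and $y'$ be distinct oriented components of a taut multicurve, and drill a tunnel $t$ from a point of $y$ to a point of $y'$. Each of the loops
$$y\cdot ty't^{-1}\qquad\text{and}\qquad[y,ty't^{-1}]$$
is homotopic, in a neighborhood of $y\cup t\cup y'$ in $B$, to a simple closed curve on the new surface $\partial E$. Replacing $y\cup y'$ by either curve gives a taut multicurve.
\end{lem}

\begin{proof}
The feet of the tunnel cut $y$ and $y'$ into arcs. For the product, join their ends by two strands along the tunnel, with a half turn if the orientations require it.

For the commutator, first double $y$ and $y'$, so that four ends arrive at each foot. Join them by four strands with a quarter turn. If the strands are numbered cyclically, the two copies of $y$ then run from $1$ to $4$ and from $2$ to $3$, while those of $y'$ run from $4$ to $3$ and from $1$ to $2$. The result is a single curve that reads $y$, $y'$, $y^{-1}$, $y'^{-1}$ in turn.

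In both cases the graphs change only by doubling edges and by placing new vertices in the middle of single or doubled edges. This creates no loops or cut vertices.
\end{proof}

\subsection{Capped curves}

Call a simple closed curve $x\subset\partial E$ \emph{capped} if, for every $i$, each component of $p_i^{-1}(x)$ is null-homotopic in $C_i$. By Dehn's lemma and an innermost disk argument, the preimage of a disjoint union of capped curves bounds a family of disjoint disks in $C_i$.

\begin{prop}\label{prop:capped}
After drilling finitely many tunnels, there is a taut multicurve $\lambda$ with capped components $x_0,x_1,\dots,x_k$ such that the monodromy of $x_j$ in $p_i$ is a 3-cycle if $j=i$ and is trivial otherwise.
\end{prop}

\begin{proof}
Start with the multicurve of Lemma \ref{lem:start}. We always apply Lemma \ref{lem:tunnel} to new parallel copies, so that the multicurve stays taut and no curve is lost.

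Label the sheets of each cover over a base point of $E$ by $\Omega=\{1,\dots,12\}$. A \emph{marking} of a curve is a point on it, with the labelings of the $k$ fibers obtained by transport along some path in $E$. Since $\pi_1(E)\to\A$ is onto, a marking can be changed by any element of $\A$. Two marked curves can be joined by a tunnel whose lifts preserve labels, and we use only such tunnels.

Let $S\subset\Omega$ and $g\in\A$. A marked oriented curve has \emph{type} $(S,g)$ if its monodromy is $g$ and if, for each $i$, its lifts that start in the sheets of $S$ are closed and null-homotopic in $C_i$. Then $g$ lies in $\A_S=\Alt(\Omega-S)^k$. Lemma \ref{lem:tunnel} gives two rules.
\begin{enumerate}
\item From types $(S,g)$ and $(S,g')$ we obtain type $(S,gg')$.
\item From types $(S,g)$ and $(S',g')$, with $g,g'\in\A_{S\cup S'}$, we obtain type $(S\cup S',[g,g'])$.
\end{enumerate}
For (2), observe that in each sheet of $S\cup S'$ both curves lift to loops, and at least one of these loops is null-homotopic.

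We claim that for $1\le m\le7$ we can obtain every type $(S,g)$ with $|S|=m$ and $g\in\A_S$. It suffices to obtain one such type in which all coordinates of $g$ are non-trivial. Indeed, by (1) and changes of marking, the elements obtained for this $S$ form a normal subgroup of $\A_S$, which is a product of non-abelian simple groups. So this subgroup is all of $\A_S$, and a further change of marking gives any other $S$ of the same size.

For $m=1$ we use $\ell$, by Lemmas \ref{lem:circle}(4) and \ref{lem:killell}. To pass from $m$ to $m+1$, apply (2) with $|S\cup S'|=m+1$ and with $g,g'$ not commuting in any coordinate. This proves the claim.

So there is a curve $y$ of type $(\{6,\dots,12\},g)$, where each coordinate of $g$ is the 5-cycle $(1\,2\,3\,4\,5)$. Fix $j\in\{0,\dots,k\}$. Mark a parallel copy $y'$ so that its 5-cycle in $p_i$ is supported on $\{5,\dots,9\}$ if $i=j$, and on $\{6,\dots,10\}$ otherwise. Let $x_j$ be the commutator curve of $y$ and $y'$.

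By path lifting, $y$ and $y'$ permute the points of the universal cover of $C_i$ that lie over the twelve marked points. Each moves only the points over its own five sheets. If $i\ne j$, the two supports are disjoint and the commutator acts trivially. If $i=j$, the supports meet in the set $U$ of points over sheet 5, and both permutations move $U$ off itself. As in the classical case of supports that meet in one point, the commutator is then the product of the disjoint 3-cycles
$$(u,\ uy'^{-1},\ uy^{-1}),\qquad u\in U.$$
It has order 3, permutes three sheets cyclically, and fixes all points over the other nine. In either case, every component of $p_i^{-1}(x_j)$ lifts to a closed curve in the universal cover of $C_i$.
\end{proof}

\section{Surgery on one cover at a time}\label{sect:surgery}

If a framed link in $E$ has trivial monodromy, then each $p_i$ extends over the surgered orbifold, and $E_i$ changes by surgery on the preimage of the link. This section proves the following.

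\begin{prop}\label{prop:surgery}
There is a framed link in $E$ with trivial monodromy such that, after surgery on it, $(H_i\cup E_i,K_i')\cong(Y_i,L_i)$ as oriented pairs for every $i$.
\end{prop}

Let $X$ be obtained from $E$ by attaching 2-handles along $x_1,\dots,x_k$. Let $\beta_1,\dots,\beta_k$ be their cocores and $\beta$ the union of these arcs, so that $X-\beta$ deformation retracts to $E$. Since the $x_j$ are capped, we may attach 2-handles to $E_i$ along all components of their preimages, inside $C_i$. This gives a submanifold $X_i\subset N_i$ whose complement is a union of compression bodies. The cover $E_i\to E$ extends to a branched cover
$$q_i\co X_i\to X.$$
It is branched only over $\beta_i$, and there the local monodromy is a 3-cycle.

Until the proof of Proposition \ref{prop:surgery}, we fix $i$ and put $\Pi=\pi_1(\Fr N_i)$. We first show that three lifts of a loop can be prescribed independently up to homotopy.

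\begin{lem}\label{lem:independent}
There is a normal subgroup $\Pi_0\subset\Pi$ of index 1 or 3, containing $\kappa$, with the following properties.
\begin{enumerate}
\item The oriented meridians of the two components of $K_i'$ have the same image in $\Pi/\Pi_0$, and it is a generator.
\item Given three sheets and $h_1,h_2,h_3\in\Pi_0$, there is a loop in $\Fr E$ whose lifts to these sheets are closed and represent $h_1,h_2,h_3$, with respect to any given paths to the base point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=\pi_1(\Fr E)$ and $G_1=\pi_1(\Fr E_i)\subset G$. Pull back the universal cover of $\Fr N_i$ to $\Fr E_i$, and let $\tO$ be the fiber of the resulting cover of $\Fr E$. The group $\Pi$ acts freely on $\tO$ with quotient $\Omega$, and it commutes with $G$. Since $C_i$ is a compression body, $G_1\to\Pi$ is onto, so $G$ acts transitively on $\tO$.

Let $\xi\in G$ be the loop $x_i$, with a framing that extends over the core of its 2-handle. Its nine closed lifts are null-homotopic in $\Fr N_i$. In the other three sheets, $\xi^3$ lifts to the boundary of a disk. Its framing is the pullback of a constant one under $\zeta\mapsto\zeta^3$, which makes two full turns. So this lift is null-homotopic too. Hence $\xi$ acts on $\tO$ with order 3 and moves only the points over three sheets.

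Call the conjugates of $\xi^{\pm1}$ \emph{cycles}. Every 3-cycle of $\Omega$ is induced by a cycle. Say that distinct points $u,v\in\tO$ are \emph{adjacent} if a cycle takes $u$ to $v$. This defines a graph on $\tO$ that is invariant under $G$ and $\Pi$. We make three observations.

(a) \emph{If $u$ and $v$ are adjacent, then a cycle taking $u$ to $v$ can be chosen with any third sheet.} Conjugate the given cycle by one that avoids the sheets of $u$ and $v$.

(b) \emph{If $u$ and $v'$ are both adjacent to $v$ and lie over different sheets, then they are adjacent.} By (a), some cycle fixes $u$ and takes $v$ to $v'$.

(c) \emph{Two points $u,v$ of the same component have a common neighbor over every sheet other than their own.} One common neighbor suffices, since cycles avoiding the sheets of $u$ and $v$ move it to the other sheets. We induct on the distance, the case $u=v$ being clear. If $v'$ is adjacent to $v$, choose a common neighbor of $u$ and $v$ that is not over the sheet of $v'$. It is adjacent to $v'$ by (b).

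Each component of the graph meets every sheet, so $\Pi$ permutes the components transitively. So does $G$, and the two actions commute. Hence all components have the same stabilizer $\Pi_0$ in $\Pi$, and it is normal.

Let $u_1,u_2,u_3$ lie over distinct sheets and let $h_1\in\Pi_0$. By (c) and (a), a product of two cycles that avoid the sheets of $u_2$ and $u_3$ takes $u_1$ to $h_1u_1$. Multiplying three elements of this kind proves (2).

It remains to identify $\Pi/\Pi_0$. It acts simply transitively on the components, so $G$ acts on them through a homomorphism $\psi\co G\to\Pi/\Pi_0$ that extends the natural surjection from $G_1$. Thus $\psi$ kills every element of $G_1$ that is trivial in $\Pi$. The meridian disk of each singular edge and each tunnel has a lift that misses $K_i'$. For $e$ this is Lemma \ref{lem:circle}(3). The framed boundaries of these disks normally generate the kernel of $G\to\pi_1(\Fr Q)$, so $\psi$ factors through $\pi_1(\Fr Q)$. By Lemma \ref{lem:circle}(4), it also kills $\ell$ with one of its framings.

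By \eqref{eq:kill} and Lemma \ref{lem:killell}, the quotient of $\Pi/\Pi_0$ by the central element $\kappa$ is generated by $\mu$ and has order dividing 3. Hence $\Pi/\Pi_0$ is abelian. The vertex $v_1$ gives a homomorphism from the binary tetrahedral group to $\pi_1(\Fr Q)$ that sends the central element to $\kappa$. That element is a commutator, so $\kappa\in\Pi_0$. Finally, each oriented meridian of $K_i'$ is represented on $\partial E_i$ by an oriented meridian of $K_i$, which is conjugate to $\mu$ in $\pi_1(Q)$. This proves (1).
\end{proof}

Let $\theta\co H_1(N_i;\Z)\to\Pi/\Pi_0$ be the induced homomorphism.

\begin{lem}\label{lem:pants}
There is a disjoint union $P^*\subset N_i$ of pairs of pants such that $\theta$ vanishes on $H_1(P^*)$, and such that surgery on $\partial P^*$, with coefficient $+1$ relative to $P^*$, turns $(H_i\cup E_i,K_i')$ into $(Y_i,L_i)$.
\end{lem}

\begin{proof}
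We first find a framed link with the same effect, on whose components $\theta$ vanishes. By \cite{Lickorish}, surgery on some framed link turns $H_i\cup E_i$ into $\Sth$. By Lemma \ref{lem:independent}(1), we can isotope its components across $K_i'$ until $\theta$ vanishes on each. Then $\theta$ extends over the surgery, and in $\Sth$ it is a reduction of the total linking number with $K_i'$.

Similarly, there is a surgery from $Y_i$ to $\Sth$ along a link that misses a Seifert surface for $L_i$, because that surface is a neighborhood of a graph. So $(Y_i,L_i)$ is obtained from an oriented link $L'\subset\Sth$ by integral surgery on curves whose total linking number with $L'$ is zero. Finally, $K_i'$ can be turned into $L'$ by crossing changes, and each is a $\pm1$ surgery on a circle of total linking number zero. Together, these three stages give the required framed link in $N_i$.

Let $c$ be a component of this link. Take an annulus with core $c$ whose framing is one less than the given framing. Join it by a short band to a Hopf band with framing $-1$ in a small ball nearby. The result is a pair of pants on which $\theta$ vanishes. Its boundary consists of a copy of $c$, an unknot $c'$ on the Hopf band, and a third curve $c''$. Coefficient $+1$ relative to this surface gives $c$ its original framing and makes $c'$ a 0-framed meridian of $c''$. The surgeries on $c'$ and $c''$ therefore cancel. Let $P^*$ be the union of these pairs of pants.
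\end{proof}

By a \emph{ribbon} we mean a thin disk $D$ in the interior of $X$, following an arc $\gamma$ with both ends on $\beta_i$, with two properties. First, $D$ meets $\beta$ transversely and only at the ends of $\gamma$. Second, $q_i^{-1}(D)$ consists of a pair of pants and nine disks. The pair of pants has three bands, which follow three lifts of $\gamma$. We call these the \emph{active} lifts. The monodromy of $\partial D$ is trivial in all $k$ covers.

\begin{lem}\label{lem:realize}
There is a family of disjoint ribbons such that the union $P$ of the pairs of pants in their preimage is isotopic to $P^*$ in $N_i$.
\end{lem}

\begin{proof}
For each component of $P^*$, start with a ribbon on the boundary of a small ball centered on $\beta_i$. Its pair of pants lies in a ball, so the associated homomorphism to $\Pi$ (see $\S$\ref{sect:frames}) has image in $\langle\kappa\rangle\subset\Pi_0$. The homomorphisms associated to $P^*$ also have image in $\Pi_0$. Splice into each ribbon a framed loop given by Lemma \ref{lem:independent}(2), applied to the three active sheets. By general position we still have disjoint ribbons, and we can choose the loops so that $P$ and $P^*$ give the same homomorphisms.

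By Lemma \ref{lem:ribbons}, it now suffices to realize any one crossing change of $P$ by a change of the ribbons. Let $\eta\subset N_i$ be its guiding arc. We isotope $\eta$ into $X_i$. By general position, and after narrowing the ribbons, $q_i(\eta)$ is an embedded arc in $X-\beta$ that meets the ribbons only at its two ends. Two lifts of this arc other than $\eta$ start on $P$. We will arrange that neither of them ends on $P$.

Pull a thin finger out of $q_i(\eta)$, avoiding the ribbons, and lasso it once around $\beta_i$. This multiplies the monodromy of the arc by a 3-cycle, which we may choose freely by choosing the path of the finger. Suppose that this 3-cycle fixes the sheet containing $\eta$. Then the lasso on $\eta$ goes around an unbranched lift of $\beta_i$ and bounds a disk that misses $P$, so $\eta$ changes only by an isotopy. The 3-cycles fixing one sheet generate $A_{11}$. So after finitely many lassos, the other two lifts that start on $P$ end on inactive sheets.

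Now push the ribbon along $q_i(\eta)$, with the required twisting, and through the ribbon at the far end. This is a regular homotopy away from $\beta$, so the result is again a family of ribbons. Upstairs, three fingers are pushed out of $P$. The one along $\eta$ makes the desired crossing change. The other two pass only through disk components of the preimage, so they change $P$ by an isotopy in $N_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surgery}.]
Apply Lemma \ref{lem:realize} for each $i$. As the ribbons are thin neighborhoods of arcs, we may take all of them to be disjoint. Give the boundary of each ribbon the coefficient $+1$ relative to the ribbon. This framed link has trivial monodromy, and an isotopy in $X-\beta$ moves it into $E$.

The preimage of all the ribbons under $q_i$ consists of a copy of $P^*$ and a family of disks, disjoint from each other and from that copy. Here we use that $q_i$ is unbranched over $\beta_j$ for $j\neq i$. These disks lie in $N_i$, so $+1$ surgery on their boundaries does not change the pair $(H_i\cup E_i,K_i')$. The proposition follows from Lemma \ref{lem:pants}.
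\end{proof}

\section{Proofs of Theorems \ref{mainthm1} and \ref{mainthm2}}\label{sect:proofs}

Perform the surgery of Proposition \ref{prop:surgery}. Each $M_i$ is now the exterior of a fusion of $L_i$. It remains to make the $M_i$ hyperbolic without changing the pairs $(H_i\cup E_i,K_i')$. We treat the two sides of $\partial E$ separately.

\begin{lem}\label{lem:Bside}
After drilling further tunnels, there is a taut multicurve $z\subset\partial E$ whose components are capped and have trivial monodromy, with the following property. If two components of $p_i^{-1}(z)$, with either orientation, are freely homotopic in $B_i$, then they are equal, and the homotopy can be deformed into this component relative to its ends.
\end{lem}

\begin{proof}
Let $y_1,\dots,y_m$ be the components of the multicurve $\lambda$ of Proposition \ref{prop:capped}. Add $m$ parallel copies of $x_0$, and join $y_j$ to the $j$th copy by a tunnel $t_j$. By Lemma \ref{lem:tunnel}, the curves
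$$z_j=y_j\,t_j\,x_0\,t_j^{-1}\,y_j^{-1}\,t_j\,x_0^{-1}\,t_j^{-1}$$
form a taut multicurve $z$. Every lift of $x_0$ is closed and null-homotopic in $C_i$, so the same is true of every lift of $z_j$.

The new group $\pi_1(B)$ is the free product of the old one with the infinite cyclic groups generated by the $t_j$. By Lemma \ref{lem:taut}, $y_j$ and $x_0$ have infinite order. So the word for $z_j$ is cyclically reduced, is not a proper power, and is not a cyclic permutation of its inverse. It is also the only one of these words that involves $t_j$. Hence the elements $z_j^{\pm1}$ are pairwise non-conjugate, and the centralizer of $z_j$ is $\langle z_j\rangle$.

A free homotopy as in the statement therefore projects to a homotopy from some $z_j$ to itself, whose track can be deformed into $z_j$. Lifting this deformation proves the lemma, since $B_i$ is aspherical.
\end{proof}

\begin{lem}\label{lem:Eside}
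We can change $E$, keeping $\partial E$, the covers $B_i\to B$, and the homeomorphism types of the pairs $(H_i\cup E_i,K_i')$, so that every $E_i$ is excellent.
\end{lem}

\begin{proof}
Let $X'$ be the result of attaching a 2-handle to $E$ along $z_1$. Since $z_1$ is essential and $\partial E$ has genus at least 3, there is no sphere in $\partial X'$. Since $z_1$ is capped and has trivial monodromy, $E_i\to E$ extends to an unbranched cover $X_i'\to X'$ with $X_i'\subset N_i$.

The manifold $E$ is the exterior in $X'$ of the cocore of the handle. By Theorem \ref{thm:myers}, this arc is homotopic relative to its endpoints to an arc with excellent exterior $E^*$. Let $E_i^*\subset X_i'$ be the preimage of $E^*$, which is also excellent. Corresponding lifts of the two arcs have the same endpoints. So an identification of $\partial E^*$ with $\partial E$ that is the identity on $\partial X'$ lifts to an identification of $\partial E_i^*$ with $\partial E_i$. The 2-handles of $X_i'$, which lie in $C_i$, fill $E_i^*$ back in to $X_i'$. Hence $C_i\cup E_i^*\cong N_i$ relative to the boundary, and we replace $E$ by $E^*$.
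\end{proof}

\begin{lem}\label{lem:hyperbolic}
The exterior $Z_i$ of the link $p_i^{-1}(z)$ in $M_i$ is hyperbolic.
\end{lem}

\begin{proof}
The manifold $Z_i$ is the union of $B_i$ and $E_i$ along the surface $F$ obtained from $\partial E_i$ by deleting a neighborhood of $p_i^{-1}(z)$. Both pieces are irreducible, and $F$ is incompressible in both, by Lemmas \ref{lem:taut} and \ref{lem:Eside}. So $Z_i$ is irreducible.

Let $T$ be an incompressible torus that meets $F$ minimally. If it misses $F$, then it lies in the compression body $B_i$, because $E_i$ is atoroidal. It is then parallel to $\partial M_i$.

Otherwise $F$ cuts $T$ into incompressible annuli. Each annulus in $E_i$ is parallel to an annulus in $\partial E_i$, which by minimality contains a component of $p_i^{-1}(z)$. No two components are parallel, by Lemma \ref{lem:Bside}, so it contains exactly one. Thus every curve of $T\cap F$ is peripheral in $F$. By Lemma \ref{lem:Bside}, each annulus in $B_i$ is also homotopic, within $B_i$ and relative to its boundary, into the neighborhood of a single component in $\partial E_i$. Hence $T$ is homotopic into $\partial Z_i$, and so it is boundary parallel (see \cite[$\S$5]{Wald}).

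An atoroidal Seifert fibered manifold has at most three boundary components, while $Z_i$ has at least thirteen. So $Z_i$ is hyperbolic by \cite{ThurstonBAMS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}.]
Let $\tau$ be the product of the Dehn twists of $\partial E$ about the components of $z$. Let $Q(n)$ be obtained by regluing $E$ to $B$ by $\tau^n$. Since $z$ has trivial monodromy, $\tau$ lifts to the product $\tau_i$ of the twists about the components of $p_i^{-1}(z)$. So
$$M_i(n)=B_i\cup_{\tau_i^n}E_i$$
is a 12-fold cover of $Q(n)$ with a single boundary torus.

Since $z$ is capped, $\tau_i$ extends over $H_i$ by twists in disks that miss $K_i'$. Therefore
$$(H_i\cup_{\tau_i^n}E_i,\;K_i')\cong(Y_i,L_i)$$
for every $n$. The manifold $M_i(n)$ is the exterior of $K_i$ in this closed manifold, and $K_i$ is a fusion of $K_i'$ along a band in $H_i$. Thus $M_i(n)$ is the exterior of a fusion of $L_i$ in $Y_i$.

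On the other hand, $M_i(n)$ is obtained from $Z_i$ by filling the cusps along $p_i^{-1}(z)$ with slopes $\pm1/n$ relative to $\partial E_i$. By Lemma \ref{lem:hyperbolic} and the hyperbolic Dehn surgery theorem \cite[Thm 5.8.2]{ThurstonNotes}, all $k$ manifolds $M_i(n)$ are hyperbolic for large $n$. By Lemma \ref{lem:rigid}, each admits hidden symmetries and is a 12-fold cover of a hyperbolic orbifold with one $S^2(3,3,3)$ cusp and group $\pi_1(Q(n))$. This orbifold does not depend on $i$, by Mostow--Prasad rigidity.

The volumes of the $M_1(n)$ are less than the volume of $Z_1$ and converge to it (see \cite[Ch 6]{ThurstonNotes}). So we obtain infinitely many distinct orbifolds of bounded volume. A commensurability class contains only finitely many orbifolds below a given volume, by \cite{Borel} in the arithmetic case and by discreteness of the commensurator \cite{Margulis} otherwise. Hence infinitely many classes occur.
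\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}.]
Let $L_i\subset\Sth$ be the split union of $J_i$ and an unknot, and apply Theorem \ref{mainthm2}. The birth of the unknot, followed by the saddle along the band, is a concordance from $J_i$ to $K_i$. The complements are 12-fold covers of one orbifold, so they are commensurable and have the same volume.
\end{proof}

\section{Further Remarks}\label{sect:remarks}

Our concern has been to control the knots, but the proof also bears on two conjectures about their number. The knots obtained from a fixed link have bounded volume, contrary to \cite[Conj 1.2]{CDHMMW}. Pairwise non-concordant knots $J_i$, with $k$ large, give many knot complements of one volume in a commensurability class, contrary to \cite[Conj 5.2]{RW}.

The cover of the cusp is never changed, so all of our knots have the cusp shape of the figure 8 knot. The degree 12 is the least possible for a knot complement in $\Sth$ that covers an orbifold with an $S^2(3,3,3)$ cusp (see \cite[Lem 5.5]{Hof1}). The hypothesis $[L_i]=0$ is used only in Lemma \ref{lem:pants}, to deal with the quotient of order 3 in Lemma \ref{lem:killell}.

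We control the link but not the band, which is twisted each time we perform surgery on the boundary of a disk that it crosses. In particular, the construction gives no way to exclude closed essential surfaces. It does not decide whether the figure 8 knot is the only small knot whose complement admits hidden symmetries.

\end{document}
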